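\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}\newcommand{\bE}{\mathbf E}\newcommand{\bL}{\mathbf L}
\newcommand{\FF}{\mathbb F}\newcommand{\EE}{\mathbb E}\newcommand{\cU}{\mathcal U}\newcommand{\cD}{\mathcal D}
\newcommand{\bj}{\mathbf j}\newcommand{\ord}{\operatorname{ord}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\title{A Lindemann--Weierstrass theorem for lacunary $E$-series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Siegel--Shidlovskii theory describes the values of entire functions that satisfy both Siegel's growth conditions and a linear differential equation. We keep the growth conditions and replace the equation by a gap condition. We prove that the values of these series and the values of $E$-functions generate linearly disjoint rings, and we obtain an algebraic independence theorem of Lindemann--Weierstrass type. For instance, the numbers $\sum_k 1/(b^k)!$, where $b\geq2$ is not a perfect power, are algebraically independent over the field generated by all values of $E$-functions. The main tool is a Subspace Theorem in which the coefficients are values of $E$-functions and factorials take the place of $S$-units.
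\end{abstract}

\maketitle

\section{Introduction}

The model for all results on the values of series of the form $\sum a_nz^n/n!$ dates from 1885.

\begin{thmx}[Lindemann--Weierstrass]\label{thm: LW}
The exponentials of $\Q$-linearly independent algebraic numbers are algebraically independent.
\end{thmx}

Siegel isolated two properties of the exponential function that account for this theorem. One is arithmetic and the other is differential. We shall need to keep them apart.

\begin{defn}
An \emph{$E$-series} is a series $f(z)=\sum_{n\geq0}a_nz^n/n!$ with coefficients in a number field for which there is $C>0$ such that, for all $n$, the conjugates of $a_n$ and a common denominator of $a_0,\dots,a_n$ are bounded by $C^{n+1}$. It is an \emph{$E$-function} if it satisfies a non-zero linear differential equation over $\Qbar[z]$. It is \emph{lacunary} if the number of $n\in[x,2x]$ with $a_n\neq0$ is bounded independently of $x$.
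\end{defn}

Let $\bE$ be the ring of values of $E$-functions at algebraic points. Beukers' refinement \cite{Be} of the Siegel--Shidlovskii theorem traces every algebraic relation in $\bE$ back to a relation between functions; see \cite{AF} for a recent account. Delaygue \cite{De} combined it with Andr\'e's $E$-operators \cite{An} to extend the linear form of Theorem~\ref{thm: LW} to all $E$-functions.

These results depend on the differential equation, and something has to replace it if it is dropped: the expansion in the factorial base shows that every real number is the value at $1$ of an $E$-series. The classical substitute is a gap condition on the indices $n_k$ of the non-zero coefficients. When $n_{k+1}/n_k$ tends to infinity fast enough, transcendence and algebraic independence were obtained by Cijsouw--Tijdeman \cite{CT} and Nishioka \cite{Ni}. Bounded ratios were reached by means of the Subspace Theorem.

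\begin{thmx}[Corvaja--Zannier \cite{CZ}]\label{thm: CZ}
If $\liminf n_{k+1}/n_k>1$ and $\alpha$ is algebraic with $0<|\alpha|<1$, then $\sum_k\alpha^{n_k}$ is transcendental.
\end{thmx}

The proof of Theorem~\ref{thm: CZ} uses that the terms are $S$-units for a fixed finite set $S$, which $\alpha^n/n!$ is not. The values of lacunary $E$-series thus fall outside both theories. We show that they are independent of $\bE$ and, under a mild hypothesis, of each other.

For a number field $K\subset\C$, let $\bL_K$ be the $K$-algebra generated by the numbers $f(\alpha)$, where $f\in K[[z]]$ is a lacunary $E$-series and $\alpha\in K$. Our first result is the following.

\begin{thm}\label{thm: main}
The rings $\bL_K$ and $\bE$ are linearly disjoint over $K$. In particular, every element of $\bL_K$ outside $K$ is transcendental over $\bE$.
\end{thm}

The second assertion follows from the first because $\Qbar\subset\bE$. Now consider several series $f_i=\sum_na_{i,n}z^n/n!$, $1\leq i\leq t$, and put $a_n=(a_{1,n},\dots,a_{t,n})$. Given $q>1$, we call $n$ \emph{$q$-separated} if $a_{n'}=0$ for all $n'\neq n$ in $[n/q,qn]$.

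\begin{thm}\label{thm: indep}
Let $f_1,\dots,f_t$ be lacunary $E$-series. Assume that there are $q,R>1$ such that, for all large $x$, the vectors $a_n$ with $n\in[x,Rx]$ and $n$ $q$-separated span $\Qbar^t$. Then, for every non-zero algebraic $\alpha$, the numbers $f_1(\alpha),\dots,f_t(\alpha)$ are algebraically independent over $\bE$.
\end{thm}

Linear independence modulo polynomials would not be a sufficient hypothesis. Put $N_1=4$, $N_{k+1}=N_k!$ and $s_k=\sum_{j\leq k}1/N_j!$. The lacunary $E$-series
$$
f_1=\sum_k\frac{z^{N_k}}{N_k!}\quad\text{and}\quad f_2=\sum_k\Big(2s_{k-1}\frac{z^{N_k}}{N_k!}+\frac{z^{2N_k}}{N_k!^2}\Big)
$$
satisfy $f_2(1)=f_1(1)^2$. For a single series, Theorem~\ref{thm: indep} gives an analogue of Theorem~\ref{thm: LW}.

\begin{cor}\label{cor: LW}
Let $f$ be an $E$-series whose non-zero coefficients have indices $n_1<n_2<\cdots$ with $1<\liminf n_{k+1}/n_k\leq\limsup n_{k+1}/n_k<\infty$. Let $\alpha_1,\dots,\alpha_r$ be non-zero algebraic numbers such that no $\alpha_i/\alpha_j$, $i\neq j$, is a root of unity. Then the numbers $f^{(l)}(\alpha_i)$, $l\geq0$, $1\leq i\leq r$, are algebraically independent over $\bE$.
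\end{cor}

The method also applies to series which are not sparse at all, but which agree with a multiple of an $E$-function on long blocks of indices.

\begin{thm}\label{thm: blocks}
Let $f=\sum a_nz^n/n!$ be an $E$-series and $g=\sum b_nz^n/n!$ an $E$-function, both in $\Q[[z]]$. Let $\alpha\in\Q$ and $\lambda>1$. Let $(N_k)$ be an increasing sequence of integers with $\log N_{k+1}/\log N_k\to1$, and let $q_k$ be rational numbers of logarithmic height $O(N_k)$. Assume that, for all $k$,
$$
a_n=q_kb_n\quad(N_k<n\leq\lambda N_k)\qquad\text{and}\qquad\sum_{n>N_k}(a_n-q_kb_n)\frac{\alpha^n}{n!}\neq0.
$$
Then $f(\alpha)$ is not a quotient of two elements of $\bE$. In particular, it is transcendental.
\end{thm}

Examples are $\sum_{n\geq1}\lfloor\log n\rfloor/n!$ and the sum of $1/n!$ over the integers $n$ with no decimal digit~$9$.

\section{Diophantine properties of factorials and of values of $E$-functions}

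\subsection{A Subspace Theorem for factorials}

The number $N!$ involves more and more primes as $N$ grows. However, if $\log N'\sim\log N$, then $N!^{1/N}$ and $N'!^{1/N'}$ have almost the same factorisation. This allows us to treat factorials as $S$-units, provided that we have many scales $N$ with comparable logarithms.

\begin{defn}
A set of positive integers is \emph{rich} if, for all $m$ and $k$, it contains integers $N_1<\dots<N_m$ with $N_1\geq k$, $N_{i+1}\geq kN_i$ and $N_m\leq N_1^{1+1/k}$.
\end{defn}

An increasing sequence with $\log N_{k+1}/\log N_k\to1$ is rich. If a union of two sets is rich, then so is one of them, by the pigeonhole principle. Hence every rich set belongs to an ultrafilter $\cU$ all of whose members are rich. We fix such an ultrafilter. Sequences $x=(x_N)$ are identified when they agree on a member of $\cU$, and limits, inequalities and the symbols $o$ and $O$ are understood along $\cU$.

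We write $h$ for the absolute logarithmic height and put $h_N=N\log N$. A sequence of rational numbers is \emph{small} if $h(x_N)=o(h_N)$. Small sequences form a field $\FF$. Let $\EE$ be the ring of complex sequences generated by $\FF$ and $\bE$. For a complex sequence $x$, put
$$
v(x)=-\lim\frac{\log|x_N|}{h_N}.
$$

\begin{thmx}[Fischler--Rivoal \cite{FR1}]\label{thm: FR}
Given $\eta_1,\dots,\eta_r\in\bE$, there is $C$ such that, for all $T\geq2$ and all integers $b_j$ with $|b_j|\leq T$, the sum $\sum b_j\eta_j$ is zero or has modulus at least $T^{-C}$.
\end{thmx}

It follows that
\begin{equation}\label{eq: Liouville}
v(x)=0\quad\text{for every non-zero }x\in\EE.
\end{equation}
For $e\in\R$, consider the sequence
$$
D_e(N)=\prod_{p\leq N}p^{\lfloor eN/(p-1)\rfloor}.
$$
The estimates of Chebyshev and Mertens give $v(D_e)=-e$ and $D_eD_{e'}/D_{e+e'}\in\FF$. Together with Legendre's formula, they show that $n(N)!/D_e\in\FF$ whenever $n(N)/N\to e$.

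\begin{thm}\label{thm: sub}
Let $L_1,\dots,L_n$ be linear forms in $n$ variables with coefficients in $\EE$ and non-zero determinant. Let $c_j,e_j$ be real numbers with $c_1+\dots+c_n<e_1+\dots+e_n$. If $x=(x_1,\dots,x_n)$ is a sequence of rational points such that
\begin{equation}\label{eq: system}
x_j\in D_{e_j}\Z\quad\text{and}\quad|L_j(x)|\leq\exp(c_jh_N)\qquad(1\leq j\leq n),
\end{equation}
then $x_1,\dots,x_n$ are linearly dependent over $\FF$.
\end{thm}

For algebraic coefficients and $e_j=0$, this is a case of the Subspace Theorem with moving targets of Ru and Vojta \cite{RV}, which needs no richness. We have not been able to remove the richness hypothesis in general. Doing so would prove that every real irrational element of $\bE$ has irrationality exponent $2$. That is known for $E$-functions in $\Q[[z]]$ at rational points \cite{FR2} and remains open for $e^{\sqrt2}$. The hypothesis is harmless here, because a lacunary series provides approximations at every scale.

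\subsection{Factorials as constants}

Put $\FF[D]=\sum_e\FF D_e$ and $\EE[D]=\sum_e\EE D_e$. These are integral domains. By \eqref{eq: Liouville} the sums are direct, and $v(\sum q_aD_{-a})$ is the least $a$ with $q_a\neq0$. The next result is a Liouville inequality in which the heights of elements of $\EE[D]$ do not appear. Multiplying a form by many monomials, as we do in its proof, is a device of Steinmetz \cite{St} and of Corvaja and Zannier.

\begin{prop}\label{prop: Liouville}
Let $y_1,\dots,y_M$ be sequences of rational numbers of height $O(h_N)$ that are linearly independent over $\FF[D]$. There is $C$ such that, for all $g_1,\dots,g_M\in\EE[D]$,
$$
v(g_1y_1+\dots+g_My_M)\leq\min_iv(g_i)+C.
$$
\end{prop}

\begin{proof}
We may assume that the $y_i$ are integers with $v(y_i)>-C_0$ for some $C_0>0$, and that $\min v(g_i)=v(g_1)=0$. Suppose that $v(\sum g_iy_i)>2MC_0$.

Let $\mathcal A\subset[0,\infty)$ be the finite set of those $a$ for which $D_{-a}$ occurs in some $g_i$. A large box in the free abelian group generated by $\mathcal A$ is a finite set $\mathcal B\subset\R$ such that $\mathcal B'=\{b:b+\mathcal A\subset\mathcal B\}$ contains at least half of $\mathcal B$.

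Let $x$ be the point with coordinates $x_{i,b}=y_iD_{-b}$, for $1\leq i\leq M$ and $b\in\mathcal B$. For $b\in\mathcal B'$, expanding $D_{-b}\sum g_iy_i$ writes it as $L_{1,b}(x)$, where $L_{1,b}$ is a linear form over $\EE$. For all other pairs $(i,b)$, let $L_{i,b}$ be the coordinate form. The form $L_{1,b}$ involves $x_{1,b}$ and no $x_{1,b'}$ with $b'<b$, so the determinant is non-zero.

Now \eqref{eq: system} holds with $e_{i,b}=-b$, with $c_{1,b}=-b-2MC_0$ for $b\in\mathcal B'$, and with $c_{i,b}=-b+C_0$ otherwise. We have $\sum(c_{i,b}-e_{i,b})<MC_0|\mathcal B|-2MC_0|\mathcal B'|\leq0$. By Theorem~\ref{thm: sub}, the $y_iD_{-b}$ are linearly dependent over $\FF$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm: sub}}

We follow the plan of Schmidt's proof \cite{Sc1}, with an auxiliary polynomial that also depends on $z$. It involves further variables $X$ on which the differential system acts, as in the graded Pad\'e approximants of \cite{Ch,FR2}.

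The \emph{size} of a polynomial $P$ with algebraic coefficients is the sum of $\log^+|P|_w$ over all places $w$, weighted as for the absolute height. Here $|P|_w$ is the maximum of the absolute values of the coefficients if $w$ is finite, and their sum if $w$ is infinite. The size is subadditive under products. For variables divided into $m$ blocks with weights $d_1,\dots,d_m$, the \emph{length} of a multi-index $b=(b_{ij})$ is $|b|=\sum_{i,j}b_{ij}/d_i$. We use two known results.

\begin{thmx}[Evertse; see {\cite[Proposition 12.1]{EF}}]\label{thm: Ev}
For $m,n\geq2$ there is $C$ with the following property. Let $R\in\Qbar[Y_1,\dots,Y_m]$ be non-zero, of size $S$, and homogeneous of degree $d_i$ in the block $Y_i$ of $n$ variables. Let $V_1,\dots,V_m$ be hyperplanes of $\Q^n$ with given bases. Assume that $d_i\geq Cd_{i+1}$ and $d_ih(V_i)\geq C(d_1+S)$ for all $i$. Then $\partial^bR(y_1,\dots,y_m)\neq0$ for some $b$ with $|b|<1/2$ and some $y_i\in V_i$ whose coordinates in the given bases are integers bounded by $C$.
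\end{thmx}

\begin{thmx}[B\'ezout inequalities; see {\cite[Theorem 1.1 and Corollary 6.8]{MS}}]\label{thm: MS}
Let $g_1,\dots,g_r\in\Qbar[x_1,\dots,x_r]$ have size at most $S$ and degree at most $\delta_j$ in $x_j$. Let $a$ run over their isolated common zeros in $(\Qbar^\times)^r$, with multiplicities $\mu(a)$. Then
$$
\sum_a\mu(a)\leq r!\,\delta_1\cdots\delta_r\quad\text{and}\quad\sum_a\mu(a)h(a_r)\leq r!\,\delta_1\cdots\delta_{r-1}S.
$$
\end{thmx}

\subsection{Two lemmas}\label{sec: lemmas}

Fix $m$. Let $(N_1,\dots,N_m)$ run through a sequence along which
\begin{equation}\label{eq: scales}
N_1\to\infty,\qquad N_{i+1}/N_i\to\infty,\qquad\log N_m/\log N_1\to1.
\end{equation}
Asymptotic notation involving the $N_i$ refers to this sequence, and constants may depend on $m$. Put
$$
\rho=\prod_{p\leq N_m}p^{1/(p-1)},\qquad\ell=\log\rho,\qquad B=N_1\cdots N_m,\qquad d_i=B/N_i,\qquad H=B\ell.
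$$
Then $h(\rho)=\ell=\log N_m+O(1)$, so that $h_{N_i}\sim N_i\ell=H/d_i$. The \emph{$\rho$-size} of a polynomial $P(z,\dots)$ is the size of $P(\rho z,\dots)$.

\begin{lem}\label{lem: flow}
Any finite set of $E$-functions occurs among the coordinates of a column $f$ of $E$-functions satisfying $zf'=Af$, where $A$ is a matrix over $\Q[z]$ with the following property. For a fundamental matrix $W$ of this system, write
$$
\Phi(z,s)=W(z)W(z(1+s))^{-1}=\sum_{t\geq0}\Phi_t(z)s^t.
$$
Then $\Phi_t$ has entries in $\Q[z]$ of degree at most $t\deg A$. Moreover, $\sum_{t\leq N_i}\Phi_t(z)s^t$ and any truncation of $f$ in degree $O(N_i)$ have $\rho$-size $o(N_i\ell)$.
\end{lem}

\begin{proof}
By \cite[Th\'eor\`emes 4.2 and 4.3]{An}, every $E$-function is annihilated by an $E$-operator. Such an operator has no finite singularity other than $0$, which is regular. It has a basis of solutions $(F_1,\dots,F_\mu)z^\Lambda$, where the $F_j$ are $E$-functions and $\Lambda$ is a triangular matrix over $\Q$.

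Companion matrices for $z\,d/dz$ give a system $zg'=A_0g$ over $K[z]$, for some number field $K$. If $\omega_1=1,\omega_2,\dots$ is a basis of $K$, then $f=(\omega_ag)_a$ satisfies a system over $\Q[z]$. Up to a constant change of basis, this system is the direct sum of the conjugates of the first one. Conjugates of $E$-operators are $E$-operators, so we may take $W=F(z)z^\Lambda$, with $F$ a matrix of $E$-functions and $\Lambda$ as above. By Liouville's formula, the $E$-function $\det F$ has the form $cz^be^{\beta z}$. Hence $G=z^bF^{-1}$ is a matrix of $E$-functions too.

The equation $(1+s)\partial_s\Phi=-\Phi A(z(1+s))$ gives the assertion on $\Phi_t$. For $n=O(N_i)$, the numbers $\rho^n/n!$ are integral above all $p\leq N_m$, and they have a common denominator $e^{O(N_i)}$. Their conjugates are at most $(2N_m/N_i)^{O(N_i)}=e^{o(N_i\ell)}$. So the truncation of any fixed $E$-function in degree $O(N_i)$ has $\rho$-size $o(N_i\ell)$. The bound for $\Phi$ follows from
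$$
z^b\Phi(z,s)=F(z)(1+s)^{-\Lambda-b}G(z(1+s)),
$$
because the entries of $(1+s)^{-\Lambda-b}$ are $G$-functions.
\end{proof}

Consider $m$ blocks of variables $(X_i,Y_i)$, where $X_i$ is a matrix that can be multiplied on the right by $A$ and $Y_i$ is a vector. Put $d(z)=B$, and $d(w)=d_i$ for every variable $w$ of the $i$-th block. The vector field $\cD=z\partial_z-\sum_i(X_iA)\cdot\partial_{X_i}$ has the integral curves $s\mapsto(z(1+s),X\Phi(z,s),Y)$. For a polynomial $P(z,X,Y)$, consider the expansion
\begin{equation}\label{eq: expansion}
P\big(z(1+s),X\Phi(z,s)+\Xi,Y+\Upsilon\big)=\sum_{t,a,b}\binom{\cD}{t}\frac{\partial_X^a\partial_Y^bP}{a!\,b!}\;s^t\,\Xi^a\Upsilon^b.
\end{equation}
Give $s^t\Xi^a\Upsilon^b$ the weight $t/B+|a|+|b|$. Let $\ord_pP$ be the least weight of a monomial whose coefficient does not vanish at the point $p$. Let $I_\sigma$ be the ideal generated by the coefficients of the monomials of weight less than $\sigma$.

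The \emph{truncated expansion} is obtained by replacing $\Phi$ with $\sum_{t\leq N_i}\Phi_ts^t$ in the $i$-th block. This amounts to a substitution $\Xi_i\mapsto\Xi_i+O(s^{N_i+1})$, and $s^{N_i+1}$ is heavier than $\Xi_i$. So truncation changes neither the ideals $I_\sigma$ nor the terms of least weight at any point.

The next lemma is a variant of Faltings' product theorem \cite{Fa}, with a multiplicity estimate as in \cite{Ph}. A similar comparison between coordinates and vector fields, without heights, is used in \cite{OA}.

\begin{lem}\label{lem: zero}
Let $P\neq0$ have $\rho$-size $o(H)$ and degree $O(d(x))$ in each variable $x$, and let $0<\sigma=O(1)$. The following holds far enough along the sequence \eqref{eq: scales}. If $\ord_pP\geq\sigma+1/2$ at a point $p$ with $z=1$, then $P$ has order at least $\sigma$ along the integral curve of $\cD$ through $p$.
\end{lem}

\begin{proof}
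We work on the open set $z\neq0$. By Lemma~\ref{lem: flow}, the truncated expansion has $\rho$-size $o(H)$ and degree $O(d(x))$ in each $x$. Differentiating \eqref{eq: expansion} gives
\begin{equation}\label{eq: stable}
\cD I_\tau\subset I_{\tau+1/d(z)}\quad\text{and}\quad\partial_wI_\tau\subset I_{\tau+1/d(w)}\quad(w\neq z).
\end{equation}
Let $n_0$ be the number of variables and $\theta=1/(2n_0)$. Choose nested components through $p$ of the zero sets of $I_{\sigma+j\theta}$, $0\leq j\leq n_0$. They are proper subvarieties, so two consecutive ones coincide. We obtain $Z\ni p$, of codimension $r\geq1$, which is a component of the zero sets of both $I_\tau$ and $I_{\tau+\theta}$ for some $\tau\geq\sigma$. Let $(\mathcal O,\mathfrak m)$ be the local ring along $Z$ and $\mu$ the length of $\mathcal O/I_\tau$. It suffices to prove that $\cD$ is tangent to $Z$.

Write $\Delta_z=\cD$ and $\Delta_w=\partial_w$. Let $J$ be a set of variables such that $(\Delta_x)_{x\in J}$ is a basis of the normal space of $Z$ at its generic point. Choose generators $t_x$ of $\mathfrak m$ with $\Delta_xt_y\equiv\delta_{xy}\bmod\mathfrak m$. If $g\in I_\tau\mathcal O$ has initial form $\sum c_kt^k$, then $\Delta^kg\equiv k!\,c_k\bmod\mathfrak m$ for all $k$ of that degree. By \eqref{eq: stable}, $c_k=0$ whenever $\sum k_x/d(x)\leq\theta$. The monomials $t^k$ satisfying this inequality are therefore independent in the graded ring of $\mathcal O/I_\tau$, and
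\begin{equation}\label{eq: mult}
\mu\gg\prod_{x\in J}d(x).
\end{equation}

Now let $J$ be such that $(\partial_x)_{x\in J}$ is a basis of the normal space. Tuples of roots of unity are Zariski dense. So we can form $r$ combinations of the truncated generators of $I_\tau$, with roots of unity as coefficients, that have $Z$ as a component of their zero set. Use $z/\rho$ as a coordinate, and translate by $1$ each coordinate that vanishes on $Z$. Then specialise the coordinates outside $J$ to sufficiently general roots of unity. We get $r$ polynomials of size $o(H)$ in $r$ variables. They have an isolated zero in the torus which lies on $Z$ and has multiplicity at least $\mu$.

Suppose that the $\partial_w$, $w\neq z$, do not span the normal space. Then $z$ is constant on $Z$, hence equal to $1$, and some set $J\ni z$ is admissible in both of the preceding paragraphs. Since $h(1/\rho)=\ell$, Theorem~\ref{thm: MS} gives $\mu\ell\leq o(H)\prod_{x\in J\setminus\{z\}}d(x)$. This contradicts \eqref{eq: mult}, because $d(z)\ell=H$.

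So we can choose $J$ not containing $z$, and Theorem~\ref{thm: MS} gives $\mu\ll\prod_{x\in J}d(x)$. If $\cD$ were not tangent to $Z$, we could exchange some $w\in J$ for $z$ in \eqref{eq: mult}. This would give $d(z)\ll d(w)$, whereas $d(z)/d(w)\geq N_1\to\infty$.
\end{proof}

\subsection{The case of a hyperplane}

\begin{prop}\label{prop: hyper}
Let $L_j,c_j,e_j$ be as in Theorem~\ref{thm: sub}, with $n\geq2$. Let $V_N\subset\Q^n$ be hyperplanes that have bases consisting of solutions of \eqref{eq: system}. Then $h(V_N)=o(h_N)$.
\end{prop}

\begin{proof}
Suppose that $h(V_N)\geq\gamma h_N$ with $\gamma>0$. Let $M_N$ be the adjugate of the matrix of the $L_j$, multiplied by a small integer so that its entries are integer combinations of finitely many fixed elements of $\bE$. By \eqref{eq: Liouville}, the norms of $M_N$ and $M_N^{-1}$ are at most $e^{o(h_N)}$. For the same reason, the $j$-th coordinate of $M_N^{-1}x$ is at most $e^{(c_j+o(1))h_N}$ for every solution $x$.

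Choose $f$ as in Lemma~\ref{lem: flow}, with coefficients in a number field $K$, so that these elements of $\bE$ occur in $f(1)$. If $X$ is a matrix with $n^2$ rows, arrange the entries of $Xf(z)$ into a square matrix $M(z,X)$. Then $M_N=M(1,X_N)$ for an integer matrix $X_N$ of height $o(h_N)$, and
\begin{equation}\label{eq: horizontal}
M(1+s,X_N\Phi(1,s)+\Xi)=M_N+M(1+s,\Xi).
\end{equation}

Let $\bar c$ and $\bar e$ be the means of the $c_j$ and of the $e_j$. Put $\varepsilon=(\bar e-\bar c)/4$, and fix an integer $\kappa>2\max_j(|c_j|,|e_j|)$. Let $m$ be large and fixed. Since all members of $\cU$ are rich, there is a sequence of tuples satisfying \eqref{eq: scales} along which all the estimates above hold for $N=N_1,\dots,N_m$.

\smallskip
\emph{Step 1: the auxiliary polynomial.} For a multi-index $b$, put $c(b)=\sum c_jb_{ij}/d_i$ and $e(b)=\sum e_jb_{ij}/d_i$. Let $M^{[i]}$ be the truncation of $M(z,X_i)$ in degree $\kappa N_i$. Let $\nu$ be the total number of entries of $X_1,\dots,X_m$. We look for $P\in\Q[z,X,Y]$ of degree less than $B$ in $z$, of degree less than $\nu d_i$ in each entry of $X_i$, and homogeneous of degree $d_i$ in $Y_i$, such that:
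\begin{itemize}
\item[(i)] every monomial $z^tX^aY^b$ of $P$ satisfies $e(b)\geq m(\bar e-\varepsilon)$;
\item[(ii)] every monomial $z^tX^au^b$ of $P\big(z,X,(M^{[i]}u_i)_i\big)$ satisfies $c(b)-t/B\leq m(\bar c+\varepsilon)$.
\end{itemize}

For a uniformly random $b$ of multidegree $(d_i)$, both $c(b)$ and $e(b)$ are sums of $m$ independent bounded variables, with means $\bar c$ and $\bar e$ respectively. By Hoeffding's inequality, each of the events $e(b)<m(\bar e-\varepsilon)$ and $c(b)>m(\bar c+\varepsilon)$ has probability at most some $p_m$ that decays exponentially in $m$. Let $T$ be the number of monomials with the prescribed degrees. Condition (i) leaves at least $(1-p_m)T$ unknowns. A monomial excluded by (ii) has $t<m\kappa B$, so (ii) consists of at most $m\kappa(1+1/\nu)^\nu p_mT$ linear equations over $K$. For large $m$, there are at least $2[K:\Q]$ times more unknowns than equations.

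Write the polynomials in the basis $z^t/\prod_{p\leq N_m}p^{\lfloor t/(p-1)\rfloor}$. It differs from the basis $(z/\rho)^t$ by divisors of $\prod_{p\leq N_m}p=e^{o(H)}$. By Lemma~\ref{lem: flow}, the equations then have size $\sum_id_i\,o(N_i\ell)+o(H)=o(H)$. Siegel's lemma provides a solution $P\neq0$ of $\rho$-size $o(H)$. By (ii),
\begin{equation}\label{eq: small}
\big|P\big(z,X,(M^{[i]}u_i)_i\big)\big|\leq e^{(m(\bar c+\varepsilon)+o(1))H}
\end{equation}
whenever $|z|\leq2$, $|X_i|\leq e^{o(N_i\ell)}$ and $|u_{ij}|\leq e^{(c_j+o(1))N_i\ell}$.

\smallskip
\emph{Step 2: vanishing at $z=1$.} Put $X^0=(X_{N_i})_i$ and
$$
G(s,\Xi,Y)=P(1+s,X^0\Phi(1,s)+\Xi,Y).
$$
This is a non-zero polynomial in $\Xi$ and $Y$, holomorphic for $|s|<1$. Let $\iota=O(1)$ be the least length $|a|$ of a monomial $\Xi^a$ occurring in $G$. A \emph{grid point} is a tuple $y=(y_i)$ as in Theorem~\ref{thm: Ev}, for the hyperplanes $V_{N_i}$ and their bases of solutions. We claim that
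\begin{equation}\label{eq: order}
\ord_{(1,X^0,y)}P\geq\iota+1\quad\text{for every grid point }y.
\end{equation}

Let $|s|\leq1/2$ and $|\Xi_i|\leq r_i$. Here $r_i=e^{-o(N_i\ell)}$ is chosen so that $M_i'=M_{N_i}+M(1+s,\Xi_i)$ has an inverse of norm at most $e^{o(N_i\ell)}$. By \eqref{eq: horizontal}, $M_i'$ differs from the corresponding value of $M^{[i]}$ by at most $e^{(-\kappa+o(1))N_i\ell}$. Since $\kappa>\max c_j-\min c_j$, the bound \eqref{eq: small} therefore holds for $G(s,\Xi,(M_i'u_i)_i)$ as well. This polynomial too contains only monomials $\Xi^a$ with $|a|\geq\iota$. By Cauchy's inequality, the bound improves by a factor $e^{(-\kappa\iota+o(1))H}$ when $|\Xi_i|\leq e^{-\kappa N_i\ell}$ for all $i$. If also $|\Upsilon_i|\leq e^{-\kappa N_i\ell}$, then $u_i=M_i'^{-1}(y_i+\Upsilon_i)$ lies in the allowed range. On this polydisc we obtain
$$
|G(s,\Xi,y+\Upsilon)|\leq e^{(m(\bar c+\varepsilon)-\kappa\iota+o(1))H}.
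$$
Suppose that \eqref{eq: order} fails, and let $\beta s^t\Xi^a\Upsilon^b$ be a non-zero term of least weight in $G(s,\Xi,y+\Upsilon)$. Since $|a|\geq\iota$, we have $t<B$ and $|b|<1$. Cauchy's inequality gives
\begin{equation}\label{eq: upper}
|\beta|\leq e^{(m(\bar c+\varepsilon)+\kappa+o(1))H}.
\end{equation}

On the other hand, $\beta$ is the value at $(1,X^0,y)$ of a coefficient of the truncated expansion. That coefficient is a polynomial over $\Q$ of $\rho$-size $o(H)$ and of degree at most $(1+\deg A)B$ in $z$. Its denominator is thus at most $e^{(1+\deg A+o(1))H}$. By (i), its monomials $Y^{b'}$ satisfy $e(b')\geq m(\bar e-\varepsilon)-\kappa$. Up to an error $\sum_{N_i\geq p}d_i$, the $p$-adic valuation of $y^{b'}$ is at least
$$
\frac{(m(\bar e-\varepsilon)-\kappa)B}{p-1}\ \ (p\leq N_1),\qquad-\frac{m\kappa B}{p-1}\ \ (N_1<p\leq N_m),\qquad0\ \ (p>N_m).
$$
Multiply by $\log p$ and sum. The errors contribute $O(B)$. The middle range contributes $o(H)$, because $\log N_m\sim\log N_1$. The product formula now gives
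$$
|\beta|\geq e^{(m(\bar e-\varepsilon)-\kappa-1-\deg A+o(1))H}.
$$
This contradicts \eqref{eq: upper} as soon as $2m\var\epsilon>2\kappa+1+\deg A$, and \eqref{eq: order} is proved.

\smallskip
\emph{Step 3: moving to a point of small height.} Let $\mathcal G$ be the Zariski closure of the curve $s\mapsto(1+s,\Phi(1,s))$. It is an irreducible variety over $\Qbar$ that does not depend on the $N_i$. Choose $a$ with $|a|=\iota$ such that $\Xi^a$ occurs in $G$. For $(z,g)\in\mathcal G$, put
$$
R_{z,g}(Y)=\frac1{a!}(\partial_X^aP)(z,X^0g,Y).
$$
This polynomial is non-zero on a dense open subset of $\mathcal G$. By \eqref{eq: order} and Lemma~\ref{lem: zero}, we have $\partial^bR_{z,g}(y)=0$ for all $(z,g)\in\mathcal G$, all grid points $y$ and all $b$ with $|b|<1/2$.

Among the coordinates of $\mathcal G$, choose a transcendence basis containing $z$. The points where $z/\rho$ and the other members of this basis are roots of unity are dense in $\mathcal G$. Outside a fixed hypersurface, all their coordinates have height $O(\ell)$. At a suitable such point, $R_{z,g}$ is non-zero and has size $o(H)$. Since $d_ih(V_{N_i})\geq(\gamma+o(1))H$ and $d_i/d_{i+1}\to\infty$, this contradicts Theorem~\ref{thm: Ev}.
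\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm: sub}]
We use Schmidt's reduction to hyperplanes. We may assume that $x\neq0$. Since $\bE$ is stable under complex conjugation, we may also replace each $L_j$ by its real or imaginary part while keeping the determinant non-zero.

Let $g_1,\dots,g_n$ realise the successive minima of the parallelepiped $|L_j|\leq\exp(c_jh_N)$ in the lattice $\bigoplus_jD_{e_j}\Z$. Write these minima as $\exp((\lambda_j+o(1))h_N)$. We have $\lambda_1\leq0$, and Minkowski's theorem with \eqref{eq: Liouville} gives $\sum\lambda_j=\sum e_j-\sum c_j>0$. Choose $k$ with $\lambda_k\leq0<\lambda_{k+1}$. Then $x$ lies in the span $V$ of $g_1,\dots,g_k$. It suffices to show that $h(V)=o(h_N)$.

For subsets $I,J$ of $\{1,\dots,n\}$ with $n-k$ elements, let $L_I,g_J$ be the exterior products and $c_I,e_I,\lambda_J$ the corresponding sums. We multiply the $g_J$ by the small integer $\prod_{p\leq N}p^n$, so that they lie in $\bigoplus_ID_{e_I}\Z$. Number the $r=\binom nk$ vectors $g_J$ as $w_1,\dots,w_r$ by increasing $\lambda_J$, and call these sums $\mu_1\leq\dots\leq\mu_r$. The last set is $\{k+1,\dots,n\}$ and $\mu_{r-1}<\mu_r$. The hyperplane spanned by $w_1,\dots,w_{r-1}$ is the annihilator of $g_1\wedge\dots\wedge g_k$, so it has the same height as $V$.

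The forms $\Lambda_I=\exp(-c_Ih_N)L_I$ satisfy $|\Lambda_I(w_j)|\leq\exp((\mu_j+o(1))h_N)$. By Davenport's lemma \cite{Sc1}, we can number them and find $w_j'\in w_j+\Z w_1+\dots+\Z w_{j-1}$ such that
$$
|\Lambda_i(w_j')|\leq\exp\big((\min(\mu_i,\mu_j)+o(1))h_N\big).
$$
(Let $\Lambda_r$ be the form with the largest coefficient in the relation that the forms satisfy on the span of $w_1,\dots,w_{r-1}$. Apply induction to the other forms on this span. Then reduce $w_r$ modulo $w_1',\dots,w_{r-1}'$ with respect to those forms.)

Thus $w_1',\dots,w_{r-1}'$ solve a system \eqref{eq: system} for the forms $L_I$, with exponents whose sum is arbitrarily close to
$$
\sum_Ic_I+\sum_J\lambda_J-(\mu_r-\mu_{r-1})=\sum_Ie_I-(\mu_r-\mu_{r-1}).
$$
Proposition~\ref{prop: hyper} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm: main} and \ref{thm: indep}}

Replacing $f(z)$ by $f(\alpha z)$, we only need to consider values at $1$. Let $f_1,\dots,f_t\in K[[z]]$ be lacunary $E$-series and $\xi=(f_i(1))_i=\sum_na_n/n!$.

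Let $n_1(N)<n_2(N)<\cdots$ be the integers $n>N$ with $a_n\neq0$, and put $\lambda_j=\lim n_j(N)/N$. We keep only the $j$ for which $\lambda_j$ is defined and finite. Each interval $[x,2x]$ contains $\lambda_j$ for boundedly many $j$. Put
$$
s=\sum_{n\leq N}\frac{a_n}{n!},\qquad\tau_j=\frac{a_{n_j(N)}}{n_j(N)!}\in(K\FF)^tD_{-\lambda_j},\qquad s_r=s+\sum_{j\leq r}\tau_j.
$$
Then $s$ has height $O(h_N)$, and $v(\xi-s_r)\to\infty$ coordinatewise as $r\to\infty$.

Fix $d\geq1$, and expand the monomials $s^\mu$ of degree at most $d$ in a basis of $K$ over $\Q$. Among the rational sequences so obtained, choose a maximal family $y_1,\dots,y_M$ that is linearly independent over $\FF[D]$. There is a non-zero $\Delta\in\FF[D]$ such that each $\Delta s^\mu$ is a combination of the $y_i$ with coefficients in $K\FF[D]$. We fix these combinations.

Let $F\in\bE[X_1,\dots,X_t]$ have degree at most $d$. Taylor's formula gives $F(s_r)=\sum_{\bj\leq r}F_\bj$, where $\bj$ runs over the multisets of at most $d$ indices not exceeding $r$. Here $F_\bj$ is a positive rational multiple of the derivative of $F$ at $s$ in the directions $\tau_j$, $j\in\bj$. Substituting our combinations, we get
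$$
\Delta F_\bj=\sum_ig_{i,\bj}(F)\,y_i,\qquad g_{i,\bj}(F)\in\EE[D].
$$
The maps $g_{i,\bj}$ are $\bE$-linear and send polynomials over $K$ into $K\FF[D]$. Put $\lambda_\bj=\sum_{j\in\bj}\lambda_j$. There is $C>0$, independent of $\bj$, such that
\begin{equation}\label{eq: support}
g_{i,\bj}(F)\text{ involves only sequences }D_{-a}\text{ with }|a-\lambda_\bj|\leq C/2.
\end{equation}
If $F(\xi)=0$, then $v(F(s_r))\to\infty$. Proposition~\ref{prop: Liouville} then yields, for each $i$,
\begin{equation}\label{eq: formal}
v\Big(\sum_{\bj\leq r}g_{i,\bj}(F)\Big)\to\infty\qquad(r\to\infty).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\eta_l\in\bE$ be linearly independent over $K$, and suppose that $\sum_l\eta_lF_l(\xi)=0$ with $F_l\in K[X_1,\dots,X_t]$. For $g_l\in K\FF[D]$, comparing the coefficients of each $D_e$ shows that $v(\sum\eta_lg_l)=\min v(g_l)$. So \eqref{eq: formal} for $F=\sum\eta_lF_l$ implies \eqref{eq: formal} for each $F_l$. Hence $v(F_l(s_r))\to\infty$, and $v(F_l(\xi))=\infty$. As $F_l(\xi)$ does not depend on $N$, it is zero.
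\end{proof}

For Theorem~\ref{thm: indep} we look for terms of \eqref{eq: formal} that cannot cancel. The idea of isolating terms in the powers of a sparse expansion is familiar; see \cite{BBCP}. Under the hypothesis of the theorem, all the $\lambda_j$ are finite. Call $j$ \emph{good} if $n_j(N)$ is $q$-separated along $\cU$. In that case $\lambda_k/\lambda_j\notin(1/q,q)$ for all $k\neq j$. Call a $d$-tuple $\bj$ \emph{isolated} if the only multiset $\mathbf k$ of at most $d$ indices with $|\lambda_\bj-\lambda_{\mathbf k}|\leq C$ is that of $\bj$.

\begin{lem}\label{lem: isolated}
Only $O(J^{d-1})$ tuples of good indices in $\{1,\dots,J\}^d$ fail to be isolated.
\end{lem}

\begin{proof}
Consider an inequality $|\lambda_\bj-\lambda_{\mathbf k}|\leq C$ with $\mathbf k\neq\bj$. Arrange its $n\leq2d$ signed terms by decreasing index, $J+O(1)\geq i_1\geq\dots\geq i_n$. Let $S_r$ be the sum of the first $r$ terms, so that $|S_{r-1}|\leq n\lambda_{i_r}+C$ and $|S_n|\leq C$. Put $c=\min(1/2,1-1/q)$. Call the position $r$ \emph{free} if $\lambda_{i_r}>2C/c$ and $|S_{r-1}|<c\lambda_{i_r}$.

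If $r$ is not free, then $\lambda_{i_r}$ is bounded or comparable to $|S_{r-1}|$. The previous terms then leave $O(1)$ choices for $i_r$. So there are $O(J^{d-1})$ inequalities with fewer than $d$ free positions.

If $r$ is free, then $|S_r|>\lambda_{i_r}/2>2C$. Hence $r<n$, the position $r+1$ is not free, and $i_r-i_{r+1}=O(1)$. An inequality with $d$ free positions thus consists of $d$ consecutive pairs of nearby indices, each starting at a free position. We discard the $O(J^{d-1})$ tuples $\bj$ that have two nearby entries. Each pair then consists of one entry of $\bj$ and one of $\mathbf k$. Let $r,r+1$ be the positions of the first pair whose entries differ. One of them is good, so $|S_{r+1}|\geq c\lambda_{i_r}>C$. Then $r+1<n$ and the position $r+2$ is not free, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: indep}]
Suppose that $F(\xi)=0$, where $F\in\bE[X_1,\dots,X_t]$ has degree exactly $d\geq1$. By hypothesis, there is $R'$ such that, in any block of $R'$ consecutive indices, the vectors $\tau_j$ with $j$ good span $\C^t$. Divide $\{1,\dots,J\}$ into such blocks. For large $J$, Lemma~\ref{lem: isolated} provides a product of $d$ blocks in which every tuple $\bj$ of good indices is isolated.

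For these tuples, \eqref{eq: support} and \eqref{eq: formal} force $g_{i,\bj}(F)=0$ for all $i$, and so $F_\bj=0$. The $d$-th derivative of $F$ is a constant multilinear form. We have shown that it vanishes on a product of $d$ spanning sets, which contradicts $\deg F=d$.
\end{proof}

\section{Applications}

\subsection{Values at several points}

\begin{proof}[Proof of Corollary \ref{cor: LW}]
Fix $L$ and consider the series $((z\,d/dz)^lf)(\alpha_iz)$ for $l\leq L$ and $i\leq r$. For $n=n_k$, their coefficient vector is a non-zero multiple of $(n^l\alpha_i^n)_{i,l}$. A non-zero linear form in this last vector is a non-degenerate linear recurrence in $n$. By Schmidt's theorem \cite{Sc2}, its number of zeros is bounded by some $z_0$ depending only on $r$ and $L$. So any $z_0+1$ of the vectors span, and Theorem~\ref{thm: indep} applies at $\alpha=1$. The values obtained are related to the $f^{(l)}(\alpha_i)$ by an invertible matrix over $\Qbar$.
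\end{proof}

Series with different supports can be treated together.

\begin{prop}
For $b\geq2$, put $f_b(z)=\sum_{k\geq0}z^{b^k}/(b^k)!$. Let $\alpha_1,\dots,\alpha_r$ be as in Corollary~\ref{cor: LW}. Then the numbers $f_b^{(l)}(\alpha_i)$, where $b$ is not a perfect power, $l\geq0$ and $1\leq i\leq r$, are algebraically independent over $\bE$.
\end{prop}

\begin{proof}
Fix finitely many such bases. For $b\neq b'$, the ratio $\log b/\log b'$ is irrational. Hence $k\log b$ is equidistributed modulo $\log b'$, uniformly over long intervals of values of $k$. If $q$ is close enough to $1$, at least half of the powers $b^k$ in any long enough such interval are $q$-separated. As in the previous proof, their coefficient vectors span the coordinates attached to $b$. Theorem~\ref{thm: indep} applies.
\end{proof}

\subsection{Series that follow an $E$-function on long blocks}

\begin{lem}\label{lem: Ridout}
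Let $\zeta=\eta/\eta'$ with $\eta,\eta'\in\EE$. Let $r$ be a sequence of rational numbers such that $\delta N!\,r\in\Z$ for a small sequence $\delta$ of positive integers. If $v(\zeta-r)>1$, then $\zeta=r$.
\end{lem}

\begin{proof}
Choose a small positive integer $\delta'$ with $\delta'D_1r\in\Z$, and $\varepsilon>0$ with $v(\zeta-r)>1+2\varepsilon$. Apply Theorem~\ref{thm: sub} to $x=(\delta'D_1r,\delta'D_1)$ and the forms $\eta'x_1-\eta x_2$ and $x_2$, with $(e_1,e_2)=(0,1)$ and $(c_1,c_2)=(-2\varepsilon,1+\varepsilon)$. We get $r\in\FF$. Then $\eta-\eta'r$ lies in $\EE$, and it vanishes by \eqref{eq: Liouville}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: blocks}]
Choose $\cU$ containing $\{N_k\}$, and suppose that $f(\alpha)$ is a quotient of elements of $\bE$. For $N=N_k$, put $\zeta=f(\alpha)-q_kg(\alpha)$ and $r=\sum_{n\leq N}(a_n-q_kb_n)\alpha^n/n!$. The hypotheses give $v(\zeta-r)\geq\lambda$ and $\zeta\neq r$. This contradicts Lemma~\ref{lem: Ridout}.
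\end{proof}

For $\sum\lfloor\log n\rfloor/n!$, take $g=\exp$, $N_k=\lceil e^k\rceil$, $q_k=k$ and $\lambda=2$. For the integers with no digit $9$, take $N_k=9\cdot10^k$, $q_k=0$ and $\lambda=11/10$.

\subsection{Fractional parts of multiples of factorials}

We end with an analogue of Ridout's theorem, which seems to be new even for $\xi=\sqrt2$. Let $\|x\|$ denote the distance from $x$ to the nearest integer.

\begin{prop}
Let $\xi$ be a real irrational quotient of two elements of $\bE$, and let $\varepsilon>0$. There is $k$ such that the integers $N\leq T$ with $\|N!\,\xi\|<N!^{-\varepsilon}$ lie in $O(\log\log T)$ intervals of the form $[x,kx]$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem: Ridout}, the set of all $N$ satisfying this inequality is not rich. So there are $m$ and $k$ such that, for every $y\geq k$, its intersection with $[y,y^{1+1/k}]$ is covered by fewer than $m$ intervals $[x,kx]$. It remains to cover $[k,T]$ by $O(\log\log T)$ intervals $[y,y^{1+1/k}]$.
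\end{proof}

\end{document}
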